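\documentclass{amsart}

\usepackage{amsmath,amsthm}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\def\Kb{{\mathbf K}}
\def\yb{{\mathbf y}}
\def\CC{{\mathcal C}}
\def\CK{{\mathcal K}}
\def\CP{{\mathcal P}}
\def\CT{{\mathcal T}}
\def\CV{{\mathcal V}}
\def\RR{{\mathbb R}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Divergence of orthogonal polynomial expansions]
{Almost everywhere divergence of orthogonal polynomial expansions:
the case of an arbitrary measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{orthogonal polynomials in several variables, Kolmogorov's theorem,
Christoffel--Darboux kernel, Lebesgue function}
\subjclass{42C05, 42C10, 41A10, 41A63}

\begin{abstract}
Kolmogorov's theorem on divergent Fourier series is shown to hold for the
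orthogonal polynomials of every compactly supported measure, in any number of
variables: there is an integrable function whose expansion diverges unboundedly
almost everywhere with respect to the absolutely continuous part of the measure.
No regularity of the measure and no bound on the polynomials is assumed. The
proof rests on the small rank of the localized reproducing kernel, which also
gives a logarithmic lower bound for the Lebesgue function off a small set.
\end{abstract}

\maketitle

\section{Introduction.}

The simplest orthogonal polynomial expansion in one variable is the Chebyshev
expansion, which is a cosine series in disguise. It converges almost everywhere
for functions in $L^p$, $p>1$, by the theorem of Carleson and Hunt. Kolmogorov
\cite{Ko} showed that for an integrable function a Fourier series can diverge
almost everywhere. One may ask whether the second phenomenon can be avoided by
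a better choice of the weight, or whether it belongs to polynomial expansions
as such.

Several partial answers are known on the line. For sufficiently regular weights,
Kolmogorov's example can be transferred by the equiconvergence theorems in
\cite{Sz}. When the orthonormal polynomials grow, divergence can be deduced from
the size of the individual terms; this is done in \cite{Me} for Jacobi weights,
and in \cite{GPRV} for a class of measures whose density is positive almost
everywhere on an interval. For uniformly bounded orthonormal systems, Olevskii
\cite{Ol} proved that the Lebesgue functions are unbounded on a set of positive
measure, and Bochkarev \cite{Bo} found an integrable function whose series
diverges on such a set. In that generality the set need not have full measure
(\cite{Ka}). Moreover, orthonormal polynomials need not be uniformly bounded,
even when the weight is bounded below (\cite{Ra}).

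In several variables the natural partial sum $S_nf$ is the orthogonal projection
of $f$ onto the polynomials of total degree at most $n$. The available theory
relies mostly on explicit formulas for the kernel of $S_n$, which exist for
special weights on the cube, the ball, the simplex and the sphere (\cite{DX}).
We know of no divergence theorem for a general measure.

Here we answer the question for all compactly supported measures and all
dimensions. If $d\mu=w\,dx+d\mu_s$ is such a measure on $\RR^d$, then there is
an $f\in L^1(\mu)$ with
$$
  \limsup_{n\to\infty}|S_nf(x)|=\infty
  \qquad\hbox{for almost every $x$ such that $w(x)>0$}.
$$
The weight $w$ is only assumed to be integrable, and the singular part $\mu_s$
is arbitrary. The same holds for measures on spheres. We also prove that the
Lebesgue function of $S_n$ is at least a constant times $\log n$ outside a small
part of $\{w>0\}$. This is the counterpart, for orthogonal expansions, of a
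theorem of Erd\H{o}s and V\'ertesi \cite{EV} on interpolation in one variable.

Since nothing is known about the size or the asymptotics of the polynomials, we
count dimensions instead. The kernel of $S_n$, multiplied by a polynomial of
degree $m$ that vanishes on the diagonal, has rank $O(mn^{d-1})$. The reproducing
property keeps a certain trace of this kernel away from zero. Together these two
facts force the kernel to be large at every scale.

Section 2 contains the notation and this basic estimate. The Lebesgue function
is treated in Section 3, and the divergence theorem is proved in Section 4.

\section{Reproducing kernels and quasi-orthogonal polynomials}

\subsection{The measure and its orthogonal polynomials}

Let $\mu$ be a Borel measure on $\RR^D$ with compact support $\Omega$. After a
rescaling we can assume that $\mu(\Omega)=1$ and that $\Omega$ has diameter at
most $1$. Let $\Pi_n$ be the space of restrictions to $\Omega$ of real
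polynomials of degree at most $n$, and let $\CV_n$ be the orthogonal complement
of $\Pi_{n-1}$ in $\Pi_n$ with respect to $\mu$. The reproducing kernel of
$\Pi_n$ is denoted by $\Kb_n$, so that
$$
  S_nf(x)=\int \Kb_n(x,y)f(y)\,d\mu(y),\qquad f\in L^1(\mu).
$$
Throughout the paper, $d\ge1$ is an integer for which there is a constant
$\kappa$ with
\begin{equation}\label{dimV}
  \dim\CV_n\le\kappa\, n^{d-1},\qquad n\ge1 .
\end{equation}
Let $B(x,r)$ be the open ball in $\RR^D$, and define
$$
  \Omega_\Lambda=\{x\in\Omega:\ \mu(B(x,r))\le\Lambda r^d
     \hbox{ for all } r>0\},\qquad
  \Omega_*=\bigcup_{\Lambda>0}\Omega_\Lambda .
$$

Our results hold $\mu$-almost everywhere on $\Omega_*$. The main case is $d=D$.
Then \eqref{dimV} is automatic, and by the Hardy--Littlewood maximal theorem
$\Omega_*$ contains Lebesgue almost every point of $\Omega$. A statement that
holds $\mu$-almost everywhere on $\Omega_*$ therefore holds Lebesgue almost
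everywhere on the set where the density of $\mu$ is positive. The same is true,
with surface measure in place of Lebesgue measure, when $\Omega$ lies on a
sphere of dimension $d=D-1$.

The following lemma is a qualitative form of the Christoffel--Darboux formula
(cf.\ \cite{DX}). It says that the columns of the modified kernel are
quasi-orthogonal polynomials.

\begin{lem}\label{lem:rank}
Let $1\le k\le n$, and let $\psi$ be a polynomial of degree at most $k$ with
$\psi(0)=0$. Then for every $y\in\Omega$ the function
$x\mapsto\psi(x-y)\Kb_n(x,y)$ belongs to
$\CV_{n-k+1}\oplus\dots\oplus\CV_{n+k}$. This space has dimension at most
$2^d\kappa\,kn^{d-1}$.
\end{lem}

\begin{proof}
The function is in $\Pi_{n+k}$. If $p\in\Pi_{n-k}$, then
$$
  \int\psi(x-y)p(x)\Kb_n(x,y)\,d\mu(x)=\psi(0)p(y)=0
$$
by the reproducing property. The dimension is bounded by \eqref{dimV}.
\end{proof}

\subsection{Localization of the kernel}

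For $m\ge1$ let
$$
  u_m(s)=\frac{\sin((2m+1)\arcsin s)}{(2m+1)s}.
$$
Up to sign, the numerator is the Chebyshev polynomial of degree $2m+1$. Thus
$u_m$ is an even polynomial of degree $2m$, $u_m(0)=1$, and
$|u_m(s)|\le\min\{1,1/(ms)\}$ for $0<s\le1$. We define the vector polynomial
$$
  \psi_m(z)=(\psi_{m,1}(z),\dots,\psi_{m,D}(z))=m\,u_m(|z|)^2\,z,
  \qquad z\in\RR^D .
$$
It has degree at most $5m$ and vanishes at the origin. For $|z|\le1$,
\begin{equation}\label{psi}
  |\psi_m(z)|\le\min\Bigl\{m|z|,\frac1{m|z|}\Bigr\},\qquad
  \sum_{j\ge0}|\psi_{2^j}(z)|\le4 .
\end{equation}
The size of $\Kb_n$ at distance about $1/m$ from the diagonal is measured by
$$
  F_{n,m}(x,y)=|\psi_m(x-y)|\,|\Kb_n(x,y)| .
$$

\begin{prop}\label{prop:scale}
Given $\Lambda,a>0$, there is a $c_0>0$ with the following property. If
$n\ge8(d+1)m$, and $G\subset\Omega_\Lambda$ satisfies $\mu(G)\ge a$, then
\begin{align}
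  \sup_{x\in G}\int F_{n,m}(x,y)\,d\mu(y)&\ge c_0, \label{L1}\\
  \int_G\int F_{n,m}(x,y)^2\,d\mu(y)\,d\mu(x)&\ge c_0\,mn^{d-1}. \label{L2}
\end{align}
\end{prop}

\begin{proof}
Write $t=mn^{d-1}$. Below, $C$ denotes constants that do not depend on $n$, $m$
or $G$. Since $\int\Kb_n(x,x)\,d\mu(x)=\dim\Pi_n$, the set
$$
  G'=\{x\in G:\ \Kb_n(x,x)\le(2/a)\dim\Pi_n\}
$$
has measure at least $a/2$. On this set $\Kb_n(x,x)\le Cn^d$.

Let $N=\lfloor n/(4(d+1))\rfloor$, so that $N\ge n/(8(d+1))$, and put
$$
  p_x(y)=u_m(|x-y|)^2\,u_N(|x-y|)^{d+1}.
$$
This is a polynomial in $y$ of degree at most $4m+n/2\le n$, it is bounded by $1$
on $\Omega$, and $p_x(x)=1$. Hence $\int\Kb_n(x,y)p_x(y)\,d\mu(y)=1$. For
$x\in G'$, the Cauchy--Schwarz inequality bounds the part of this integral over
$B(x,\delta/n)$ by
$$
  \bigl(\Kb_n(x,x)\,\mu(B(x,\delta/n))\bigr)^{1/2}\le C\delta^{d/2}.
$$
We fix $\delta>0$ so that the right side is at most $1/2$. Define
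$$
  T_j(x,y)=\frac{x_j-y_j}{m|x-y|^2}\,u_N(|x-y|)^{d+1}
  \qquad\hbox{if $|x-y|\ge\delta/n$},
$$
and $T_j(x,y)=0$ otherwise. Outside $B(x,\delta/n)$ we have
$\sum_j\psi_{m,j}(x-y)T_j(x,y)=p_x(y)$. Consequently,
\begin{equation}\label{trace}
  \sum_{j=1}^D\int_{G'}\int\psi_{m,j}(x-y)\Kb_n(x,y)T_j(x,y)\,d\mu(y)\,d\mu(x)
  \ge\frac a4 .
\end{equation}

Next we estimate $T_j$. By its definition,
$$
  |T_j(x,y)|\le\frac n{\delta m}\min\{1,(N|x-y|)^{-d-1}\}.
$$
We have $\mu(B(x,r))\le\Lambda r^d$ for $x\in G'$, and this implies
$\mu(G'\cap B(y,r))\le\Lambda(2r)^d$ for every $y$. Summing over dyadic shells
gives
\begin{equation}\label{schur}
  \sup_{x\in G'}\int|T_j(x,y)|\,d\mu(y)\le\frac Ct,\qquad
  \sup_{y\in\Omega}\int_{G'}|T_j(x,y)|\,d\mu(x)\le\frac Ct .
\end{equation}

Consider the operators
\begin{align*}
  \CK_jg(x)&=\int\psi_{m,j}(x-y)\Kb_n(x,y)g(y)\,d\mu(y), & x&\in G',\\
  \CT_jh(y)&=\int_{G'}T_j(x,y)h(x)\,d\mu(x), & y&\in\Omega .
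\end{align*}
By Lemma \ref{lem:rank} with $k=5m$, the rank $\rho$ of $\CK_j\CT_j$ is at most
$Ct$. Its trace is the $j$-th term in \eqref{trace}, so that
$|\tr\CK_j\CT_j|\ge a/(4D)$ for some $j$. By \eqref{schur} and Schur's test,
$\CT_j$ has norm at most $C/t$ both from $L^\infty(G')$ to $L^\infty(\mu)$ and
from $L^2(G')$ to $L^2(\mu)$.

The operator $\CK_j\CT_j$ has at most $\rho$ nonzero eigenvalues, and each of
them is bounded by its norm on $L^\infty(G')$. Therefore
$$
  \frac a{4D}\le\rho\cdot\frac Ct\sup_{x\in G'}\int F_{n,m}(x,y)\,d\mu(y),
$$
which proves \eqref{L1}. The trace is also bounded by $\sqrt\rho$ times the
Hilbert--Schmidt norm. Therefore
$$
  \frac a{4D}\le\sqrt\rho\cdot\frac Ct
  \Bigl(\int_{G'}\int F_{n,m}(x,y)^2\,d\mu(y)\,d\mu(x)\Bigr)^{1/2},
$$
which proves \eqref{L2}.
\end{proof}

\section{Growth of the Lebesgue function}

The Lebesgue function of $S_n$ is
$$
  \lambda_n(x)=\int|\Kb_n(x,y)|\,d\mu(y).
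$$
It is the norm of the functional $f\mapsto S_nf(x)$ on $C(\Omega)$, and
$\lambda_n\ge1$ because $S_n1=1$.

\begin{thm}\label{thm:leb}
For every $\varepsilon>0$ there is an $\eta>0$ such that
$$
  \mu\{x\in\Omega_*:\ \lambda_n(x)\le\eta\log n\}\le\varepsilon,
  \qquad n\ge1 .
$$
\end{thm}

\begin{proof}
Choose $\Lambda$ with $\mu(\Omega_*\setminus\Omega_\Lambda)\le\varepsilon/2$, and
let $c_0$ be the constant of Proposition \ref{prop:scale} for $a=\varepsilon/4$.
Let $J$ be the number of powers of two $m$ with $8(d+1)m\le n$. There is an
$n_0$ such that $J\ge\frac12\log n$ for $n\ge n_0$. We take $\eta<ac_0/16$ so
small that $\eta\log n_0<1$. The set in the theorem is then empty for $n\le n_0$.

Let $n>n_0$, and suppose that
$G=\{x\in\Omega_\Lambda:\lambda_n(x)\le\eta\log n\}$ has measure at least $2a$.
For each of the $J$ values of $m$, the subset of $G$ on which
$\int F_{n,m}(x,y)\,d\mu(y)<c_0/2$ has measure less than $a$, by \eqref{L1}.
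Hence the integral of $F_{n,m}$ over $G\times\Omega$ is at least $ac_0/2$.
Adding these inequalities and using \eqref{psi}, we obtain
$$
  \frac{ac_0}4\log n\le4\int_G\lambda_n\,d\mu\le4\eta\log n,
$$
contrary to the choice of $\eta$. Thus $\mu(G)<\varepsilon/2$.
\end{proof}

By Fatou's lemma, the set of $x\in\Omega_*$ at which $\lambda_n(x)=o(\log n)$ has
measure at most $\varepsilon$, for every $\varepsilon>0$. The uniform
boundedness principle now gives the following.

\begin{cor}
For $\mu$-almost every $x\in\Omega_*$ we have
$\limsup\lambda_n(x)/\log n>0$, and there is an $f\in C(\Omega)$ for which the
sequence $S_nf(x)$ is unbounded.
\end{cor}

For $d=1$ the order $\log n$ is attained by the Chebyshev weight. For $d\ge2$ we
do not know whether it can be raised to $(\log n)^d$, which is the order of the
Lebesgue constant for the product Chebyshev weight.

\section{Divergence of the orthogonal expansions}

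We come to the main result of the paper. It is enough to use the degrees that
are powers of two, and we set
$$
  S^*f(x)=\sup_{k\ge0}|S_{2^k}f(x)| .
$$

\begin{thm}\label{thm:main}
There is an $f\in L^1(\mu)$ such that
$$
  \limsup_{k\to\infty}|S_{2^k}f(x)|=\infty
  \qquad\hbox{for $\mu$-almost every $x\in\Omega_*$}.
$$
In fact, this holds for all $f$ outside a set of first category in $L^1(\mu)$.
\end{thm}

The proof is by contradiction. Its first step, the reduction to a weak type
inequality for point masses, follows a familiar pattern (cf.\ \cite{St}).

\begin{lem}\label{lem:weak}
If Theorem \ref{thm:main} fails, then there are $\Lambda,A>0$ and a set
$E\subset\Omega_\Lambda$ with $\mu(E)>0$ such that
\begin{equation}\label{weak}
  \mu\Bigl\{x\in E:\ \sup_k\Bigl|\sum_{i=1}^N\Kb_{2^k}(x,y_i)\Bigr|>s\Bigr\}
  \le\frac{AN}s
\end{equation}
for all $s>0$, all $N\ge1$ and all $y_1,\dots,y_N\in\Omega$.
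\end{lem}

\begin{proof}
We use three classical facts about a sequence of continuous linear operators
$U_k$ from $L^1(\mu)$ to the measurable functions on a finite measure space $Y$.
Let $U^*f=\sup_k|U_kf|$.
\begin{itemize}
\item (Saks \cite{Sa}.) There is a measurable $Y_0\subset Y$ such that
$U^*f<\infty$ almost everywhere on $Y_0$ for every $f$, while $U^*f=\infty$
almost everywhere on $Y\setminus Y_0$ for all $f$ outside a set of first
category.
\item (Banach; see \cite[Chapter VI]{GR}.) If $U^*f<\infty$ almost everywhere for
every $f$, then $U^*$ is continuous in measure.
\item (Nikishin \cite{Ni}; see also \cite[Chapter VI]{GR}.) If $U^*$ is
continuous in measure, then it is of weak type $(1,1)$ after the removal from
$Y$ of a set of arbitrarily small measure.
\end{itemize}
Take $U_k=S_{2^k}$ and $Y=\Omega_*$. If the theorem fails, then $\mu(Y_0)>0$, so
that $\mu(Y_0\cap\Omega_\Lambda)>0$ for some $\Lambda$. The last two facts give a
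set $E\subset Y_0\cap\Omega_\Lambda$ of positive measure and a constant $A$ with
$$
  \mu\{x\in E:\ S^*f(x)>s\}\le A\|f\|_{L^1(\mu)}/s .
$$
Apply this to $f=\sum_i\chi_{B(y_i,r)}/\mu(B(y_i,r))$. As $r\to0$, $S_nf(x)$
tends to $\sum_i\Kb_n(x,y_i)$ for each $n$ and $x$. Now \eqref{weak} follows from
Fatou's lemma.
\end{proof}

We shall repeatedly use the elementary implication
\begin{equation}\label{trunc}
  \nu\{|w|>s\}\le A/s\ \hbox{ for all $s>0$}
  \quad\Longrightarrow\quad
  \int\min\{|w|,b\}^2\,d\nu\le2Ab ,
\end{equation}
valid for any measure $\nu$. The next lemma turns a weak type bound in a space
of small dimension into a uniform bound on a large set. Its proof is a change of
density of the kind introduced by Lewis \cite{Le}.

\begin{lem}\label{lem:lewis}
Let $v:G\to\RR^\rho$ be bounded and measurable, where $G\subset\Omega$. Let
$\CC\subset\RR^\rho$ be a bounded set such that
$$
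  \mu\{x\in G:\ |c\cdot v(x)|>s\}\le A/s,\qquad s>0,\quad c\in\CC .
$$
Then for every $\varepsilon>0$ there is a set $G'\subset G$ with
$\mu(G\setminus G')\le\varepsilon$ on which $|c\cdot v|\le3A\rho/\varepsilon$ for
all $c\in\CC$.
\end{lem}

\begin{proof}
Put $\theta=\rho/\varepsilon$ and $\Psi(s)=\int_0^s\min\{1,\theta/u\}\,du$. Choose
$\tau>0$ such that $\tau|c|^2\le3A^2\theta$ on $\CC$. On the positive definite
$\rho\times\rho$ matrices, the function
$$
  \log\det M-\tau\tr M-\int_G\Psi(v^{\mathsf T}Mv)\,d\mu
$$
tends to $-\infty$ when an eigenvalue of $M$ tends to $0$ or $\infty$. It
therefore has a maximum point $M$. With $q=v^{\mathsf T}Mv$ and
$\omega=\Psi'(q)$, the vanishing of the gradient reads
\begin{equation}\label{critical}
  M^{-1}=\tau I+\int_G\omega\,vv^{\mathsf T}\,d\mu .
\end{equation}
Multiply by $M$ and take the trace. Since $\omega q=\min\{q,\theta\}$, we get
$\int_G\min\{q,\theta\}\,d\mu\le\rho$. Hence $G'=\{q\le\theta\}$ satisfies
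$\mu(G\setminus G')\le\varepsilon$.

Fix $c\in\CC$, and let $w=c\cdot v$ and $b=(\theta\,c^{\mathsf T}M^{-1}c)^{1/2}$.
The Cauchy--Schwarz inequality gives $w^2\le qb^2/\theta$. It follows that
$|w|\le b$ on $G'$, and that $\omega w^2\le\min\{|w|,b\}^2$ on $G$. By
\eqref{critical} and \eqref{trunc},
$$
  \frac{b^2}\theta=\tau|c|^2+\int_G\omega w^2\,d\mu\le3A^2\theta+2Ab ,
$$
so that $b\le3A\theta$.
\end{proof}

From now on we assume \eqref{weak}, and $n$ is always a power of two. We write
$\mu^2=\mu\times\mu$. Taking $N=1$ in \eqref{weak} and integrating in $y$, we
have
\begin{equation}\label{weak2}
  \mu^2\Bigl\{(x,y)\in E\times\Omega:\ \sup_k|\Kb_{2^k}(x,y)|>s\Bigr\}
  \le\frac As .
\end{equation}
The following proposition shows that each single scale already uses up a fixed
share of this bound.

\begin{prop}\label{prop:level}
Assume \eqref{weak}. There are $\beta,\gamma>0$ and $R\ge2$ with the following
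property. Let $n\ge8(d+1)m$ and $t=mn^{d-1}$, and let $G\subset E$ satisfy
$\mu(G)\ge\mu(E)/2$. Then the set
$$
  \Sigma_{n,m}(G)=\bigl\{(x,y)\in G\times\Omega:\ |\Kb_n(x,y)|>\beta t,\quad
     R^{-1}\le m|x-y|\le R\bigr\}
$$
has $\mu^2$-measure at least $\gamma/t$.
\end{prop}

\begin{proof}
Let $a=\mu(E)/4$. The functions $\psi_{m,j}(\cdot-y)\Kb_n(\cdot,y)$, with
$y\in\Omega$ and $1\le j\le D$, form a bounded subset of a space of dimension at
most $Ct$, by Lemma \ref{lem:rank}. As $|\psi_m|\le1$, they satisfy the
hypothesis of Lemma \ref{lem:lewis} on $G$. That lemma, with $\varepsilon=a$,
gives a set $G'\subset G$ with $\mu(G')\ge a$ and
$$
  F_{n,m}\le c_1t\qquad\hbox{on $G'\times\Omega$},
$$
where $c_1$ does not depend on $n$, $m$ or $G$.

By \eqref{L2}, the integral of $F_{n,m}^2$ over $G'\times\Omega$ is at least
$c_0t$. Put $\beta=c_0/(4A)$. Since $F_{n,m}\le|\Kb_n|$, \eqref{weak2} and
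\eqref{trunc} show that the set where $F_{n,m}\le\beta t$ contributes at most
$c_0t/2$ to this integral. Hence
$$
  \mu^2\{(x,y)\in G'\times\Omega:\ F_{n,m}(x,y)>\beta t\}\ge\frac{2\gamma}t,
  \qquad \gamma=\frac{c_0}{4c_1^2}.
$$
Let $R=\max\{2,A/(\beta\gamma)\}$. If a pair in this set has $m|x-y|$ outside
$[R^{-1},R]$, then $|\Kb_n(x,y)|>R\beta t$ by \eqref{psi}. By \eqref{weak2}, such
pairs have measure at most $\gamma/t$. All the other pairs belong to
$\Sigma_{n,m}(G)$.
\end{proof}

Note that, for a given pair $(x,y)$, the condition $R^{-1}\le m|x-y|\le R$ holds
for at most $R'=2\log_2R+1$ powers of two $m$.

\begin{proof}[Proof of Theorem \ref{thm:main} for $d\ge2$]
In this case different scales can be brought to the same level by changing the
degree. Given $J$, let
$$
  m_j=2^{(d-1)j},\qquad n_j=2^{k-j},\qquad 1\le j\le J,
$$
where $k$ is so large that $n_j\ge8(d+1)m_j$ for all these $j$. The $m_j$ are
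distinct, and $m_jn_j^{d-1}=2^{(d-1)k}=:t$ does not depend on $j$. The sets
$\Sigma_{n_j,m_j}(E)$ all lie in the set \eqref{weak2} with $s=\beta t$, and no
pair belongs to more than $R'$ of them. Proposition \ref{prop:level} gives
$$
  \frac{J\gamma}t\le\frac{R'A}{\beta t},
$$
which is false for large $J$.
\end{proof}

For $d=1$ the level $t$ does not depend on $n$, and a single point mass is not
enough. As in Kolmogorov's example, we use many point masses and align the signs
of their contributions. The idea of choosing the points at random is Bochkarev's
(\cite{Bo}).

\begin{lem}\label{lem:one}
Assume \eqref{weak}, and let $d=1$. There is a constant $C_*$ with the following
property. For every $r>0$ and all sufficiently large powers of two $n$, there is
a set $G\subset E$ with $\mu(G)\ge\mu(E)/2$ such that
$$
  \int_{|x-y|\ge r}|\Kb_n(x,y)|\,d\mu(y)\le C_*,\qquad x\in G .
$$
\end{lem}

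\begin{proof}
Let $e=\mu(E)$ and $M=32A/e$. By Lemma \ref{lem:rank}, the functions
$(x_j-y_j)\Kb_n(x,y)$ of $x$ lie in a space of dimension at most $2\kappa$. Lemma
\ref{lem:lewis} gives sets $G_n\subset E$ with $\mu(E\setminus G_n)\le e/8$ on
which $|x-y|\,|\Kb_n(x,y)|$ is bounded, uniformly in $n$ and $y\in\Omega$. Hence
there is an $H\ge1$, which depends on $r$ but not on $n$, such that
\begin{equation}\label{H}
  |\Kb_n(x,y)|\le H,\qquad x\in G_n,\quad |x-y|\ge r/2 .
\end{equation}
Put $p=1/(8H)$, and fix an integer $N>2H^2$. We regard $\Omega^N$, with the
measure $\mu^N$, as a probability space.

By \eqref{weak}, the set
$$
  \Gamma=\Bigl\{(x,\yb)\in E\times\Omega^N:\
     \sup_k\Bigl|\sum_{i=1}^N\Kb_{2^k}(x,y_i)\Bigr|\le MN\Bigr\}
$$
has a complement of measure at most $A/M$ in $E\times\Omega^N$. Let $\Gamma_x$
denote its section at $x$. Let $\CP$ be the partition of $\Omega$ by dyadic cubes
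of a given size, with the cells of measure zero discarded, and let $Q(y)$ be the
cell that contains $y$. Define $\Gamma'$ as the set of all $(x,\yb)$ such that
the conditional probability of $\Gamma_x$ on $Q(y_1)\times\dots\times Q(y_N)$
exceeds $1-p^N$.

By the martingale convergence theorem, these conditional probabilities tend to
$1$ almost everywhere on $\Gamma$ as the cubes shrink. We can therefore fix
$\CP$, with cells of diameter at most $r/2$, so that the complement of $\Gamma'$
has measure at most $2A/M$. The set
$$
  E'=\{x\in E:\ \mu^N(\Gamma'_x)\ge1/2\}
$$
then satisfies $\mu(E\setminus E')\le4A/M=e/8$. None of these choices depends on
$n$.

Since the polynomials are dense in $L^2(\mu)$, the sum
$\sum_{Q\in\CP}|S_n\chi_Q|$ tends to $1$ in $L^2(\mu)$. For large $n$, the set
$$
  G=\Bigl\{x\in E'\cap G_n:\ \sum_{Q\in\CP}|S_n\chi_Q(x)|\le2\Bigr\}
$$
thus has measure at least $5e/8$. Fix $x\in G$, and write $g=\Kb_n(x,\cdot)$.

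For a cell $Q$, let $q^+(Q)$ be the largest number such that $g\ge q^+(Q)$ on a
proportion at least $p$ of $Q$, in the sense of $\mu$. Let $q^-(Q)$ be the
smallest number such that $g\le q^-(Q)$ on a proportion at least $p$ of $Q$. Then
$\Delta(Q):=q^+(Q)-q^-(Q)\ge0$, and $g$ lies between $q^-(Q)$ and $q^+(Q)$ except
on a proportion at most $2p$ of $Q$.

Let $\yb\in\Gamma'_x$. The product of the sets
$\{y\in Q(y_i):g(y)\ge q^+(Q(y_i))\}$ has conditional probability at least $p^N$,
so it meets $\Gamma_x$. This shows that $\sum_iq^+(Q(y_i))\le MN$. In the same
way, $\sum_iq^-(Q(y_i))\ge-MN$. Consequently, the independent and identically
distributed variables
$$
  \xi_i=\min\{\Delta(Q(y_i)),2H\},\qquad 1\le i\le N,
$$
have an average of at most $2M$ with probability at least $1/2$. The variance of
this average is at most $H^2/N<1/2$. By Chebyshev's inequality its expectation is
at most $2M+1$; that is,
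\begin{equation}\label{osc}
  \sum_{Q\in\CP}\mu(Q)\min\{\Delta(Q),2H\}\le2M+1 .
\end{equation}

Now let $Q$ be a cell that contains a point at distance at least $r$ from $x$. By
\eqref{H}, $|g|\le H$ on $Q$. Hence $\Delta(Q)\le2H$, and
$$
  \int_Q|g-q^-(Q)|\,d\mu\le(\Delta(Q)+4pH)\,\mu(Q)
   =(\Delta(Q)+\tfrac12)\,\mu(Q).
$$
Since $\int_Qg\,d\mu=S_n\chi_Q(x)$, it follows that
$$
  \int_Q|g|\,d\mu\le|S_n\chi_Q(x)|+(2\Delta(Q)+1)\,\mu(Q).
$$
Summing over these cells and using \eqref{osc}, we obtain the lemma with
$C_*=4M+5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d=1$]
Given $J$, let $r=2^{-J}/R$. Choose a power of two $n\ge16\cdot2^J$ and a set $G$
as in Lemma \ref{lem:one}. For $m=2,4,\dots,2^J$, Proposition \ref{prop:level}
shows that the integral of $|\Kb_n|$ over $\Sigma_{n,m}(G)$ is at least
$\beta\gamma$. These sets lie in $\{(x,y)\in G\times\Omega:|x-y|\ge r\}$, and no
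pair belongs to more than $R'$ of them. Hence $J\beta\gamma\le R'C_*$. As $C_*$
does not depend on $r$, this is false for large $J$.
\end{proof}

In the case $d=D$, Theorem \ref{thm:main} is the result announced in the
introduction. Since each $S_n$ is a partial sum of the expansion in any
orthonormal polynomial basis arranged by degree, all such expansions of $f$
diverge.

Two restrictions in the theorem are necessary. First, $L^1$ cannot be replaced by
$L^p$ with $p>1$. For the Chebyshev weight this is the Carleson--Hunt theorem,
and for the product Chebyshev weight on the square it follows from \cite{Fe}.
Second, $\Omega_*$ cannot be replaced by $\Omega$. For certain discrete measures
the operators $S_n$ are uniformly bounded on $C(\Omega)$ (\cite{Ob}), hence also
on $L^1(\mu)$, and then $S_nf$ converges at every atom for every integrable $f$.

\end{document}
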